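\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}
\newtheorem{ass}{Assumption}

\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ind}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The genealogy of semi-pushed stochastic fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limit of a reaction--diffusion front with Wright--Fisher noise of variance $1/N$ throughout the semi-pushed regime, in which the ratio $\alpha$ of the two decay rates at the leading edge lies in $(1,2)$. On the time scale $N^{\alpha-1}$, predicted by Birzu, Hallatschek and Korolev, the position of the front converges to an explicit L\'evy process, jointly with the frequencies of neutral families. It follows that the genealogy of a sample converges to an explicit $\Lambda$-coalescent. This limit is never the Beta$(2-\alpha,\alpha)$-coalescent that had been expected. It involves a second exponent, which depends on the whole shape of the front.
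\end{abstract}

\section{Introduction}

\subsection{Main results}

Our main result is a scaling limit for the stochastic reaction--diffusion equation
\begin{equation}\label{spde}
\partial_tu=\partial_x^2u+f(u)+\sqrt{u(1-u)/N}\,\dot W,
\end{equation}
the standard description of a population that invades empty territory and has $N$ individuals per unit length at saturation. Suppose that the deterministic front $U$ travels at a speed $c>2\sqrt{f'(0)}$, and let $\lambda<\mu$ be the roots of $x^2-cx+f'(0)$. The front is called \emph{semi-pushed} if $\alpha:=\mu/\lambda<2$.

We show that, on the time scale $N^{\alpha-1}$, such a front keeps its shape and evolves by jumps. These are indexed by $y>0$, and their intensity is proportional to $y^{-1-\alpha}\d y$. A jump advances the front by $\lambda^{-1}\log(1+y)$ and gives the descendants of a single individual a share
\begin{equation}\label{kappa}
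1-(1+y)^{-\kappa}\ \text{ of the front, where }\ 
\kappa:=\frac{\int U'(x)^2\e^{cx}\d x}{f'(0)\int U(x)^2\e^{cx}\d x}.
\end{equation}

\medskip

The genealogy of a critical branching Markov process with a Perron--Frobenius mean semigroup and finite variance is now well understood. Harris, Horton, Kyprianou and Powell \cite{HHKP} used a many-to-few formula to find the limiting split time of two particles, and convergence of the whole tree was proved in \cite{FR,HP}. Fronts are a main reason for wanting to go beyond this theory, and they fall outside it in two ways. First, although the individuals at a front form an approximately critical spatial branching process, its eigenfunction $\e^{cx}U(x)$ is unbounded, and the analogue of the variance constant in \cite{HHKP} is infinite when $\alpha\le2$. Second, individuals interact, so a large family changes the environment in which it grows.

Birzu, Hallatschek and Korolev \cite{BHK18,BHK21} discovered the semi-pushed regime by heuristic arguments and simulation. It lies between pulled fronts, which are associated with the Bolthausen--Sznitman coalescent \cite{BDMM,BBS}, and fully pushed fronts ($\alpha>2$), which are associated with Kingman's coalescent \cite{EP,ST}. They predicted the time scale $N^{\alpha-1}$ and genealogies with multiple mergers, and the Beta$(2-\alpha,\alpha)$-coalescent has since been the expected limit. Tourniaire \cite{Tou} and Foutel-Rodier, Schertzer and Tourniaire \cite{FST} supported this picture with a branching Brownian motion in a fixed environment, whose size and genealogy converge to those of an $\alpha$-stable branching process. That model has no interaction. For equation \eqref{spde} itself, Etheridge, Forien, Hughes and Penington \cite{EFHP} recently described the fluctuations of fully pushed fronts. We know of no earlier limit theorem for \eqref{spde} in the semi-pushed regime.

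\medskip

The precise statement needs some notation and is given in Theorem \ref{T:main}. Its main application, Proposition \ref{P:gen}, identifies the limiting genealogy of a sample. The predicted time scale is correct, and so is the exponent for small mergers, but the coalescent is not the predicted one. It would be a Beta-coalescent only if $\kappa=1$, and Proposition \ref{P:notbeta} shows that $\kappa>1$ for every $f$. The discrepancy comes from the interaction: a large family is absorbed gradually, and the front responds while this is happening.

\subsection{Set-up and assumptions}

\begin{ass}\label{A1}
The function $f\in C^2[0,1]$ is positive on $(0,1)$, with $f(0)=f(1)=0$ and $r_0:=f'(0)>0>f'(1)$. The minimal speed $c$ of a travelling front of $\partial_tu=\partial_x^2u+f(u)$ satisfies $4r_0<c^2<9r_0/2$.
\end{ass}

The condition on $c$ is equivalent to $1<\alpha<2$. The usual example is $f(u)=u(1-u)(1+2\alpha u)$. We write
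\[
r(u)=f(u)/u,\qquad \delta=\mu-\lambda,\qquad \theta=N^{\alpha-1},
\]
and note that $c=\lambda+\mu$, $r_0=\lambda\mu$ and $r\in C^1[0,1]$.

The front solves $U''+cU'+f(U)=0$, with $U'<0$, $U(-\infty)=1$ and $U(\infty)=0$. Since $c$ is minimal and $c^2>4r_0$, it decays at the faster rate $\mu$, see \cite{AW,Rothe}. We translate it so that $U(x)\sim\e^{-\mu x}$. Variation of constants then gives
\begin{equation}\label{Utail}
(U,U',U'')(x)=(1,-\mu,\mu^2)\e^{-\mu x}+O(\e^{-2\mu x}),\qquad x\to\infty.
\end{equation}
Put $U_b=U(\cdot-b)$ and $\la g,h\ra=\int gh\,\d x$. Let $\cH=L^2(\e^{cx}\d x)$, with inner product $(\cdot,\cdot)$ and norm $\|\cdot\|$, and let $\|g\|_1^2=\|g\|^2+\|g'\|^2$. Thus $\kappa=\|U'\|^2/(r_0\|U\|^2)$.

\medskip

As in \cite{HN,DF}, ancestry is recorded by neutral hereditary labels $j\in\{1,\dots,d\}$. The densities $v_j\ge0$ of the labels are continuous random fields, adapted to a filtration $(\cF_t)$, with $u=\sum_jv_j\le1$. They solve
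\begin{equation}\label{labels}
\partial_tv_j=\partial_x^2v_j+r(u)v_j+\dot W_j
\end{equation}
in the weak sense of \cite{Walsh}. Here the $W_j$ are continuous orthogonal martingale measures, and the covariation measure of $W_i$ and $W_j$ is $N^{-1}v_i(\ind_{i=j}-v_j)\,\d t\,\d x$. In particular, $u$ solves \eqref{spde}. Solutions are constructed by the usual lattice approximation, as in \cite{Shiga,DF}. Our results apply to any solution, and uniqueness is not used. Let $\mathcal S$ be the simplex of probability vectors in $\R^d$, with vertices $\mathbf e_j$.

\begin{ass}\label{A2}
We have $v_j(0,\cdot)=p^0_ju_0$, where $p^0\in\mathcal S$ and $u_0:\R\to[0,1]$ do not depend on $N$. The function $u_0$ is continuous, and equals $1$ near $-\infty$ and $0$ near $+\infty$.
\end{ass}

We shall use Rothe's theorem \cite{Rothe}: there is $b_0\in\R$ such that the solution $\bar u$ of the equation without noise, started from $u_0$, satisfies $\bar u(t,ct+\cdot)\to U_{b_0}$ uniformly as $t\to\infty$.

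\subsection{Outline}

In Section \ref{S:mg} we introduce martingales that describe the leading edge, and prove that the bulk stays close to a travelling front. In Section \ref{S:main} we state and prove the scaling limit. Section \ref{S:gen} contains the application to genealogies.

Several tools are adaptations of known ones. Martingales built from travelling waves go back to Neveu \cite{Neveu}. The space $\cH$ is used for the stability of fronts in \cite{Sat} and for deterministic labels in \cite{GGHR}. The device of tracking a noisy front by an ordinary differential equation is taken from Stannat \cite{Stannat}. The jumps in the limit are of the type studied by Marcus \cite{Marcus}.

\section{Martingales and stability of the front}\label{S:mg}

In this section, and in the proofs of the next, we work in the frame moving at speed $c$. This adds the term $c\,\partial_xv_j$ to \eqref{labels}. We take $N$ large and put
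\[
T=(\log N)^3,\quad \ell=(\log N)^{1/5},\quad \beta=\alpha-\frac1{\log N},\quad \xi(x)=\frac{\e^{\lambda x}}N .
\]
Omitting the label from $M_j,G_j,z_j,w_j,\rho_j$ or $X_j$ below means summing over labels.

\begin{defn}
A sequence of initial states is \emph{prepared}, with $\cF_0$-measurable weights $p(0)\in\mathcal S$, if
\begin{enumerate}
\item $\|v_j(0)-p_j(0)U\|\to0$ in probability for each $j$;
\item $\la u(0),\e^{kx}\ra<\infty$ for all $k>0$, and $\P(\la u(0),\e^{\beta\lambda x}\ra\le T)\to1$.
\end{enumerate}
\end{defn}

Throughout this section the initial states are prepared. By conditioning, we may assume that $\la u(0),\e^{\beta\lambda x}\ra\le T$ always. We also fix deterministic times $t_N$ such that $t_N/\theta$ converges in $(0,\infty)$.

Since $r$ is bounded, $\e^{-C_kt}\la u(t),\e^{kx}\ra$ is a supermartingale given $\cF_0$, for every $k>0$. The weak formulation therefore extends to all the exponentially growing test functions used below.

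\subsection{Martingales at the leading edge}

Write $h\cdot W_j$ for a stochastic integral and $[\,\cdot\,]$ for quadratic variation. Define
\begin{gather*}
M_j=\e^{\lambda x}\cdot W_j,\qquad H_j=N\xi^\beta\cdot W_j,\qquad G_j=N\la v_j,\xi^\beta\ra,\\
Q_j(\d t,\d x)=N\xi^2v_j(1-v_j)\,\d t\,\d x .
\end{gather*}
Then $[M_j]=\int\d Q_j$ and $[H_j]=\int\xi^{2\beta-2}\d Q_j$. We have $G_j(0)\le CT/\theta$ and
\begin{equation}\label{dG}
\d G_j=-\gamma_NG_j\,\d t+\frac{\e}{\theta}\la v_j(r(u)-r_0),\e^{\beta\lambda x}\ra\d t+\d H_j,
\end{equation}
where $\gamma_N=\lambda^2(\beta-1)(\alpha-\beta)$ is of order $1/\log N$.

\medskip

Let $\Omega:(0,\infty)\to(0,\alpha)$ be the increasing solution of
\[
s^2\Omega''-\alpha s\Omega'+\alpha\Omega=\Omega^2,\qquad \Omega(s)\sim s\ \text{ as } s\to0,\qquad\Omega(\infty)=\alpha .
\]
In the variable $\log s$ this is the classical Fisher--KPP wave of speed $1+\alpha>2\sqrt\alpha$, see \cite{AW}. As $\alpha<2$, the constant
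\[
\omega=\frac1{\alpha-1}\int_0^\infty\Omega(s)^2s^{-1-\alpha}\d s
\]
is finite. For $\vartheta>0$ put $\phi_\vartheta=2\lambda^2N\,\Omega(\vartheta\xi/(2\lambda^2))$ and $\chi_\vartheta=\vartheta\e^{\lambda x}-\phi_\vartheta$.

\begin{lemma}\label{L:exp}
We have
\begin{equation}\label{chi}
0\le\chi_\vartheta(x)\le\vartheta\e^{\lambda x},\qquad
\theta\chi_\vartheta(x)\le\omega(2\lambda^2)^{1-\alpha}\vartheta^\alpha\e^{\mu x},
\end{equation}
and for fixed $x$ the last inequality becomes an equality as $N\to\infty$. Moreover, $\exp(-\vartheta M_j+\la v_j,\chi_\vartheta\ra-D_j^\vartheta)$ is a continuous local martingale, where
\[
D^\vartheta_j(t)=\int_0^t\Big(\la v_j(r(u)-r_0),\chi_\vartheta\ra-\frac1{2N}\la v_j^2,\phi_\vartheta^2\ra\Big)\d s .
\]
\end{lemma}

\begin{proof}
The equation for $\Omega$ reads $(s^{-\alpha}(s\Omega'-\Omega))'=s^{-1-\alpha}\Omega^2$. Hence
\[
\Big(\frac{\Omega(s)}s\Big)'=-s^{\alpha-2}\int_s^\infty\Omega(y)^2y^{-1-\alpha}\d y .
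\]
It follows that $0\le s-\Omega(s)\le\omega s^\alpha$, and that $s-\Omega(s)\sim\omega s^\alpha$ as $s\to0$. This gives the first claims.

Next, $\chi_\vartheta''-c\chi_\vartheta'+r_0\chi_\vartheta=-\phi_\vartheta^2/(2N)$. So the exponent in the lemma equals its initial value minus $\phi_\vartheta\cdot W_j+\frac12[\phi_\vartheta\cdot W_j]$.
\end{proof}

Since $1<\beta<\alpha$, \eqref{chi} also gives $\la v_j,\chi_\vartheta\ra\le C_\vartheta G_j$.

\subsection{Following the front}

\begin{lemma}\label{L:coer}
There are $R,\gamma>0$ with the following properties. Let $V=f'(U)$ on $(-R,\infty)$ and $V=c^2/8$ on $(-\infty,-R]$, and let $\tilde U=U\ind_{(-\infty,R]}$. Whenever $\|h\|_1<\infty$,
\begin{align*}
\|h'\|^2-(Vh,h)+(h,U')^2&\ge\gamma\|h\|_1^2,\\
\|h'\|^2-(r(U)h,h)+(h,U)(h,\tilde U)&\ge\gamma\|h\|_1^2 .
\end{align*}
Moreover, $(f(s)-f(U(x)))/(s-U(x))\le c^2/8$ for $s\in[0,1]$ and $x\le-R$.
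\end{lemma}

\begin{proof}
We show that each claim holds for all large $R$. For the last, note that the difference quotient is continuous on $[0,1]^2$ and is non-positive when one argument is $1$.

With $\hat h=\e^{cx/2}h$ we have
\begin{equation}\label{hardy}
\|h'\|^2=\int(\hat h')^2\d x+\frac{c^2}4\int\hat h^2\d x .
\end{equation}
Outside a fixed compact set, $c^2/4-V$ is bounded below by a positive constant, uniformly in large $R$. Suppose that the first claim fails along $R\to\infty$ and $\gamma\to0$, for functions with $\|h\|_1=1$. By local compactness and lower semicontinuity, any weak limit satisfies
\[
\|h'\|^2-(f'(U)h,h)+(h,U')^2\le0 .
\]
Now $U'$ is a nowhere vanishing solution of $h''+ch'+f'(U)h=0$. Hence the first two terms add up to at least $\|U'(h/U')'\|^2$, and the weak limit is zero. The sequence therefore tends to zero locally in $L^2$. By \eqref{hardy}, the form is then bounded away from zero along the sequence, a contradiction.

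Since $U''+cU'+r(U)U=0$, the same argument proves the second claim with $U$ in place of $\tilde U$. Finally, $\|U-\tilde U\|\to0$ as $R\to\infty$.
\end{proof}

A large family ahead of the front is not small in $\cH$, so we subtract the linear response to the noise. Put $k_t(y,x)=(4\pi t)^{-1/2}\exp(-(x-y+\delta t)^2/4t)$ and
\[
g_j(t,x)=\int_0^t\!\!\int k_{t-s}(y,x)\e^{\lambda y}W_j(\d s,\d y),\qquad z_j=\e^{-\lambda x}g_j .
\]
Then $\partial_tz_j=z_j''+cz_j'+r_0z_j+\dot W_j$. For a standard Brownian motion $\mathsf b$ and $h\ge0$,
\begin{equation}\label{k2}
\int k_t(y,x)^2h(x)\,\d x=(8\pi t)^{-1/2}\,\E h(y-\delta t+\mathsf b_t).
\end{equation}
For $h(x)=\e^{\delta x}$ the right-hand side is $(8\pi t)^{-1/2}\e^{\delta y-\delta^2t/2}$. In particular, $z_j\in L^2_{\rm loc}(\R_+;\cH)$. Thus $v_j-z_j$ solves a heat equation with drift $c$ and a source in $L^2_{\rm loc}(\R_+;\cH)$. It is therefore continuous in $\cH$ and satisfies the usual energy identity.

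Define adapted $C^1$ processes $b$ and $p$, started from $0$ and $p(0)$, by
\[
\dot b=-\e^{-cb}(u-z-U_b,U_b'),\qquad \dot p_j=\e^{-cb}(v_j-p_ju,\tilde U(\cdot-b)).
\]
They exist as long as $b$ stays bounded, and $p$ stays in $\mathcal S$. After an explosion we give them arbitrary values in $\R\times\mathcal S$. Set
\[
w_j=v_j-p_jU_b,\qquad\rho_j=w_j-z_j .
\]
Let $\sigma=\min(\delta,(2-\alpha)\lambda)$ and $\varpi(x)=\min(\e^{\delta x},1,\e^{-\sigma(x-\ell)})$. We measure the deviation from a travelling front by
\[
m^2=\sum_j\Big(\ell\la g_j^2,\varpi\ra+\la z_j^2\wedge z_j^4,\e^{cx}\ra\Big),\qquad n^2=m^2+\sum_j\|\rho_j\|^2 .
\]

Fix $K,K'\ge1$. Let $\tau_0$ be the minimum of $t_N$ and the first time at which $|b|=K$ or $\sum_j([M_j]+[H_j])=K'$. Constants $C$ may depend on $K$ and $K'$ unless we say otherwise. On $[0,\tau_0]$ the definitions give
\begin{equation}\label{local}
\|U_bz_j\|+\|z^2\wedge1\|\le Cm,\quad |\dot b|+|\dot p|\le Cn,\quad \la w_j^2,\e^{cx}\wedge\e^{\mu x}\ra\le Cn^2,
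\end{equation}
with $C$ independent of $K'$. Integrals against $Q_j$ are restricted to times before $\tau_0$. We call a continuous local martingale $L$ with $L(0)=0$ \emph{negligible} if $\E[L]_{\tau_0}=O(N^{-\iota})$ for some $\iota>0$.

\begin{lemma}\label{L:noise}
We have $\E\int_0^{\tau_0}m^2\d t\to0$. If $h$ is predictable and $|h(t,x)|\le C\min(1,\e^{-\sigma(x-\ell)})$, then $(\e^{\lambda x}h)\cdot W_j$ is negligible.
\end{lemma}

\begin{proof}
We may stop $W_j$ at $\tau_0$. Put $y_1=(2-\alpha)(\log N)/(4\lambda)$. The total mass of $Q_j$ is at most $K'$, and
\begin{equation}\label{Qleft}
Q_j(\{y\le y_1\})\le C\theta N^{-1}\e^{2\lambda y_1}=CN^{-(2-\alpha)/2}.
\end{equation}
This proves the second claim.

By \eqref{k2}, $\E\int_0^\infty\la g_j^2,\varpi\ra\d t=\E\int J\,\d Q_j$, where
\[
J(y)=\int_0^\infty(8\pi t)^{-1/2}\,\E\varpi(y-\delta t+\mathsf b_t)\,\d t .
\]
The Green function of $\mathsf b_t-\delta t$ is bounded and $\int\varpi\le C\ell$, so $J\le C\ell$. For $y\ge y_1$, split the integral at $t=y/(4\delta)$. Before that time the expectation is at most $\e^{\sigma\ell-\sigma y/2}$, and so $J(y)\le C\ell y^{-1/2}$. With \eqref{Qleft}, this gives
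\begin{equation}\label{gain}
\ell\,\E\int_0^\infty\la g_j^2,\varpi\ra\d t\le C\ell^2(\log N)^{-1/2}\to0 .
\end{equation}

For $x\le0$ we have $z_j^2\e^{cx}=g_j^2\varpi$, which is covered by \eqref{gain}. For $x>0$ we use $z_j^4\e^{cx}=g_j^4\e^{(\alpha-3)\lambda x}$. Let $q(t,x)=\int_{s<t}k_{t-s}(y,x)^2Q_j(\d s,\d y)$. The kernel is bounded except where $t-s\le1$ and $|x-y|\le1$. Hence $q\le C(1+\e^{2\lambda x}/N)$, and the Burkholder--Davis--Gundy inequality gives
\[
\E g_j^4\le C\E q^2\le C(1+\e^{2\lambda x}/N)\,\E g_j^2 .
\]
For $x>0$ it follows that $\E z_j^4\e^{cx}\le C(\varpi+\e^{\delta x}/N)\E g_j^2$. By \eqref{k2}, the second term has space-time integral at most $CN^{-1}\E\int\e^{\delta y}\d Q_j$. This tends to zero, because $\theta/N\to0$ and
\begin{equation}\label{Qright}
\int\e^{\delta y}\d Q_j=\theta\int\xi^{\alpha-1}\d Q_j\le\theta\int(1+\xi^{2\beta-2})\,\d Q_j\le\theta K'.\qedhere
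\end{equation}
\end{proof}

The next lemma says that the squared deviation is small even after integration over the whole time interval, whose length is a power of $N$. This will allow us to discard all quadratic error terms.

\begin{lemma}\label{L:stab}
We have $\sum_j\sup_{[0,\tau_0]}\|\rho_j\|+\int_0^{\tau_0}n^2\d t\to0$ in probability.
\end{lemma}

\begin{proof}
The equation for $\rho$ is
\[
\partial_t\rho=\rho''+c\rho'+f(u)-f(U_b)-r_0z+\dot bU_b' .
\]
On $x\le b-R$, write $f(u)-f(U_b)$ as a difference quotient times $\rho+z$. The quotient is bounded and is at most $c^2/8$, and $|z|\le CU_b|z|$ there. On $x>b-R$,
\[
f(u)-f(U_b)-r_0z=f'(U_b)\rho+O(U_b|z|+w^2),
\]
and $w^2\le4(\rho^2\wedge1+z^2\wedge1)$ because $|w|\le1$. Also $\sup_{x>b-R}|\rho|\le C\|\rho\|_1$. Lemma \ref{L:coer}, translated by $b$, and \eqref{local} now give
\[
\frac12\frac{\d}{\d t}\|\rho\|^2\le-\gamma\|\rho\|_1^2+C\|\rho\|_1\|\rho\|^2+Cm\|\rho\| .
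\]
While $\|\rho\|$ is below a fixed small constant, the right-hand side is at most $-\frac\gamma2\|\rho\|^2+Cm^2$. By continuity and Lemma \ref{L:noise}, $\sup\|\rho\|^2+\int\|\rho\|^2\d t\to0$ in probability.

For a single label,
\begin{align*}
\partial_t\rho_j={}&\rho_j''+c\rho_j'+r(U_b)\rho_j-\dot p_jU_b\\
&+(r(U_b)-r_0)z_j+(r(u)-r(U_b))v_j+p_j\dot bU_b' .
\end{align*}
Since $|w|v_j\le|w|U_b+w^2$, the second line has norm at most $C(\|\rho\|+m)$. Moreover, $\dot p_j=\e^{-cb}(\rho_j,\tilde U(\cdot-b))+O(\|\rho\|+m)$. The second inequality of Lemma \ref{L:coer} gives $\frac{\d}{\d t}\|\rho_j\|^2\le-\gamma\|\rho_j\|^2+C(\|\rho\|^2+m^2)$, and the result follows.
\end{proof}

Let $\tau$ be the minimum of $\tau_0$ and the first time $t$ at which $\sum_j\|\rho_j(t)\|+\int_0^tn^2\d s\ge1$. Then $\P(\tau=\tau_0)\to1$. From now on all times lie in $[0,\tau]$, all martingales are stopped at $\tau$, and $o(1)$ denotes a quantity that tends to zero in probability, uniformly over these times.

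\subsection{Consequences for the martingales}

Define
\begin{equation}\label{const}
A_0=\frac{\|U'\|^2}{r_0},\qquad A=A_0\e^{\lambda b},\qquad \fa=\frac{\omega\,\delta\,(2\lambda^2)^{1-\alpha}}{\Gamma(-\alpha)A_0^\alpha}>0 .
\end{equation}

\begin{lemma}\label{L:drift}
There is a constant $C_0$, independent of $K$ and $K'$, and for each $\vartheta$ a deterministic sequence $\varepsilon_N\to0$, such that
\begin{align}
\la u^2,\e^{\mu x}\ra&\le C_0A^\alpha+C(n+n^2),\label{u2}\\
|\theta\dot D_j^\vartheta-\fa\Gamma(-\alpha)\vartheta^\alpha p_jA^\alpha|&\le\varepsilon_N+C_\vartheta(n+n^2).\label{Ddot}
\end{align}
For each $K$, we have $\lim_{K'\to\infty}\limsup_N\P\big(\sum_j([M_j]_\tau+[H_j]_\tau)=K'\big)=0$.
\end{lemma}

\begin{proof}
By \eqref{local} and the Cauchy--Schwarz inequality,
\[
\la(U_b+|w|)|w_j|,\e^{\mu x}\ra\le C(n+n^2).
\]
On $x<0$ we have used $|w|\le1$ and $2\mu>c$. This gives \eqref{u2}.

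Both $\theta\chi_\vartheta$ and $\theta\phi_\vartheta^2/N$ are at most $C_\vartheta\e^{\mu x}$, and the second tends to zero pointwise. So in $\theta\dot D_j^\vartheta$ we may replace $(u,v_j)$ by $(U_b,p_jU_b)$ at a cost $C_\vartheta(n+n^2)$. Then \eqref{Ddot} follows from Lemma \ref{L:exp}, dominated convergence and
\[
\int(f(U)-r_0U)\e^{\mu x}\d x=-\big[\e^{\mu x}(U'+\lambda U)\big]_{-\infty}^\infty=\delta .
\]

None of the constants so far depends on $K'$. By \eqref{dG} and \eqref{u2}, $H_j\ge-C$. By Lemma \ref{L:exp} with $\vartheta=1$, $\P(\inf M_j\le-x)\le C\e^{-x}$. A continuous local martingale is a time-changed Brownian motion, so tightness of its infimum implies tightness of its quadratic variation.
\end{proof}

By \eqref{u2}, the source term in \eqref{dG} is at most $C(1+n^2)/\theta$. Hence
\begin{equation}\label{intG}
\E\int_0^\tau G\,\d t\le C\log N .
\end{equation}
Moreover, if $s_0\ge0$ and $e(s)=\exp(-\gamma_N(s_0-s)^+)$, then
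\begin{equation}\label{Gdom}
0\le e(t)G_j(t)\le e(0)G_j(0)+\frac{C(\log N+(t-s_0)^+)}\theta+\int_0^te\,\d H_j .
\end{equation}

\begin{lemma}\label{L:fixed}
On the event $\{\tau=t_N\}$, both $\theta G(t_N)/T$ and $\|w_j(t_N)\|$ tend to zero in probability.
\end{lemma}

\begin{proof}
By \eqref{Gdom}, $\E[G(s);s\le\tau]\le C(\log N)/\theta$ for $s\in[t_N-T,t_N]$. This proves the first claim. It also shows that, with probability tending to one, $H_j-H_j(t_N-T)\ge-CT/\theta$ on this interval. So, with probability tending to one, the increment of $[H_j]$ over the interval is at most $T^3/\theta^2$.

Put $I_j=N^{-1}\la v_j(1-v_j),\e^{cx}\ra=\theta N\la v_j(1-v_j),\xi^{1+\alpha}\ra$. The inequality
\[
\xi^{1+\alpha}\le\theta^{-1/(2\beta)}\xi^\beta+\theta^{1/2}\xi^{2\beta}
\]
and the two bounds just obtained give $\int_{t_N-T}^{t_N}I_j\d s\to0$.

Let $\bar I=N^{-1}\la u,\e^{cx}\ra$, so that $I_j\le\bar I\le\sum_iI_i+\|u\|^2/N$. By \eqref{k2} and \eqref{Qright}, $\E\int_0^\tau\|u\|^2\d s\le C\theta$. Hence $\int_{t_N-2}^{t_N-1}\bar I\,\d s\to0$. Since $\e^{-Cs}\bar I(s)$ is a non-negative supermartingale, it follows that $\sup_{[t_N-1,t_N]}\bar I\to0$. Combining these facts with $\int_0^\tau I_j\d s\le\theta K'$, we obtain
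\[
\int_0^{t_N}(8\pi(t_N-s))^{-1/2}\e^{-\delta^2(t_N-s)/2}I_j(s)\,\d s\to0 .
\]
By \eqref{k2}, this is the quadratic variation of the $\cH$-valued stochastic integral that defines $z_j(t_N)$. So $\|z_j(t_N)\|\to0$ in probability, and Lemma \ref{L:stab} completes the proof.
\end{proof}

\section{The scaling limit}\label{S:main}

\subsection{Statement}

Let $(B,P)$ be the Markov process on $\R\times\mathcal S$ with generator
\begin{align*}
\cG\varphi(b,p)=\fa\int_0^\infty\Big[\sum_jp_j\,\varphi\Big(b+\frac{\log(1+y)}\lambda,\ &\mathbf e_j+\frac{p-\mathbf e_j}{(1+y)^{\kappa}}\Big)\\
&-\varphi(b,p)-\frac y\lambda\partial_b\varphi(b,p)\Big]\frac{\d y}{y^{1+\alpha}},
\end{align*}
with $\kappa$ and $\fa$ as in \eqref{kappa} and \eqref{const}. Thus $B$ is a L\'evy process, and $P$ is a $\Lambda$-Fleming--Viot process \cite{DK,BLG} driven by the same Poisson process.

If $q$ is a polynomial on $\mathcal S$ and $\nu\in\R$, then $\cG(\e^{{\rm i}\nu b}q)=\e^{{\rm i}\nu b}\cG_\nu q$, where $\cG_\nu q$ is a polynomial of no larger degree. The transition probabilities are therefore determined by a matrix exponential:
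\begin{equation}\label{semigroup}
\E_{(b,p)}\big[\e^{{\rm i}\nu B_t}q(P_t)\big]=\e^{{\rm i}\nu b}(\e^{t\cG_\nu}q)(p).
\end{equation}

\begin{thm}\label{T:main}
Under Assumptions \ref{A1} and \ref{A2}, let $(v_j)$ be any solution of \eqref{labels}, and let $\theta=N^{\alpha-1}$. As $N\to\infty$,
\[
\big(v_j(\theta t,c\theta t+\cdot),\,j\le d\big)_{t>0}\ \Longrightarrow\ \big(P_j(t)\,U(\cdot-B_t),\,j\le d\big)_{t>0}
\]
in finite-dimensional distributions, where $(B,P)$ starts from $(b_0,p^0)$. The profiles converge both in $\cH$ and locally uniformly.
\end{thm}

\begin{rem}\rm
Writing $(1+y)^{-s}$ as the Laplace transform of a Gamma law gives
\begin{equation}\label{gammaint}
\int_0^\infty\big((1+y)^{-s}-1+sy\big)\frac{\d y}{y^{1+\alpha}}=\Gamma(-\alpha)\frac{\Gamma(s+\alpha)}{\Gamma(s)},\qquad s>0 .
\end{equation}
Hence $\log\E\,\e^{-s\lambda(B_t-B_0)}=t\fa\Gamma(-\alpha)\Gamma(s+\alpha)/\Gamma(s)$. In particular, $B$ has mean velocity $-\fa\Gamma(-\alpha)\Gamma(\alpha)/\lambda$. On the time scale of the theorem, the noise thus slows the front by an explicit multiple of $N^{1-\alpha}$. We make no claim about the limit $t\to\infty$ for fixed $N$.
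\end{rem}

We deduce the theorem from the following statement, which can be iterated.

\begin{prop}\label{P:step}
Suppose that the initial states are prepared and that $t_N/\theta\to t\in(0,\infty)$. Then $b(t_N)$ is tight, and the states $v_j(t_N,\cdot+b(t_N))$ are prepared, with weights $p(t_N)$. For every $\nu\in\R$ and every polynomial $q$,
\[
\E\big[\e^{{\rm i}\nu b(t_N)}q(p(t_N))\,\big|\,\cF_0\big]-(\e^{t\cG_\nu}q)(p(0))\to0\quad\text{in }L^1 .
\]
\end{prop}

\subsection{Proofs}

We first describe the argument informally. Measure mass with the weight $\e^{\lambda x}$. The martingale $M_j$ is the mass of label $j$ created by the noise. Nearly all of it is created at a distance of order $\log N$ ahead of the front, so it spreads out before it arrives. The front therefore responds linearly at each instant. If $Y_j$ is the mass that has arrived, the response is
\[
\d A=\sum_j\d Y_j,\qquad \d(p_jA^\kappa)=\kappa A^{\kappa-1}\d Y_j .
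\]
The constant $\kappa$ appears because the position and the labels are governed by different linear operators, with potentials $f'(U)$ and $r(U)$. On the time scale $\theta$, the $M_j$ behave like $\alpha$-stable processes that jump one at a time. During a jump of $M_j$, the quantities $p_iA^\kappa$ with $i\ne j$ are conserved, and this gives \eqref{kappa}.

\begin{proof}[Proof of Proposition \ref{P:step}]
{\bf Step 1.} We derive the response of the front. Put
\[
h_b=\e^{cx-\mu b}U_b,\qquad\psi_b=-\mu^{-1}\e^{cx-\mu b}U_b' .
\]
These solve $h_b''-ch_b'+r(U_b)h_b=0$ and $\psi_b''-c\psi_b'+f'(U_b)\psi_b=0$. They satisfy
\[
\la U_b,h_b\ra=A/\kappa,\qquad \la U_b',\psi_b\ra=-\lambda A .
\]
By \eqref{Utail}, both functions are $\e^{\lambda x}+O(\e^{-\delta x})$ for $x>0$, and $O(\e^{cx})$ for $x<0$. The functions $\psi_b-h_b$, $\partial_bh_b$ and $\partial_b\psi_b$ are $O(\e^{cx}\wedge\e^{-\delta x})$. By \eqref{local}, their pairings with $w_j$ are $O(n)$, and $\la w_j^2,h_b+\psi_b\ra=O(n^2)$. Noting that $v_j-p_ju=w_j-p_jw$, we find that
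\begin{align*}
\la w,\psi_b\ra&\quad\text{has drift}\quad-\dot A+O(n^2),\\
\la v_j-p_ju,h_b\ra&\quad\text{has drift}\quad-\dot p_j\big(A/\kappa+\la w,h_b\ra\big)+O(n^2).
\end{align*}

Define
\begin{gather*}
X_j=\la v_j-p_ju,h_b\ra+p_j\la w,\psi_b\ra,\\
Y_j=\int_0^\cdot\Big(p_j\dot A+\frac A\kappa\dot p_j\Big)\d s,\qquad Z_j=p_jA^\kappa .
\end{gather*}
Then, exactly,
\begin{equation}\label{ode}
A=A_0+\sum_jY_j,\qquad\d Z_j=\kappa A^{\kappa-1}\d Y_j .
\end{equation}
Since $\dot p_j\la w,\psi_b-h_b\ra=O(n^2)$, the drift of $X_j$ is $-\dot Y_j+O(n^2)$. Its martingale part is $h_b\cdot W_j+\sum_i(p_j(\psi_b-h_b))\cdot W_i$. By Lemma \ref{L:noise},
\begin{equation}\label{cons}
Y_j+X_j=X_j(0)+M_j+L_j+E_j,
\end{equation}
where $L_j$ is a negligible martingale, $E_j(0)=0$, $|\dot E_j|\le Cn^2$ and $X_j(0)=o(1)$.

\medskip
{\bf Step 2.} We show that $X_j$ is essentially the mass still in transit, and that mass essentially only flows into the front. Let
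\[
\zeta(x)=\frac1{1+\e^{-\delta(x-\ell)}},\qquad\hat X_j=\la g_j,\zeta\ra,\qquad\hat Y_j=\int_0^\cdot\la g_j,\delta\zeta'-\zeta''\ra\d s .
\]
Then $\hat X_j+\hat Y_j-M_j$ is a negligible martingale. We have $|\e^{-\lambda x}h_b-\zeta|\le C\varpi$ and
\[
0\le\delta\zeta'-\zeta''=2\delta^2\zeta^2(1-\zeta)\le C(\zeta\wedge\varpi).
\]
Also $\la|g_j|,\varpi\ra\le Cm$. So $X_j-\hat X_j$ and $\d\hat Y_j/\d t$ are $O(n)$.

By \eqref{cons}, the oscillation of $X_j-\hat X_j$ over time intervals of length at most one is $o(1)$. This difference is $o(1)$ at time zero, and every unit interval contains a time at which $n^2\le\int_0^\tau n^2\d s$. Consequently $X_j=\hat X_j+o(1)$ and $Y_j=\hat Y_j+o(1)$.

Now $z_j=v_j-p_jU_b-\rho_j$, and the Cauchy--Schwarz inequality gives
\[
\la U_b+|\rho_j|,\e^{\lambda x}\zeta\ra\le C\e^{-\delta\ell/2}=o(1/T).
\]
Since $v_j\ge0$, we conclude that
\begin{equation}\label{mono}
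X_j=\la v_j,\e^{\lambda x}\zeta\ra+o(1),\qquad Y_j(s')-Y_j(s)\ge-o(1)\ \text{ for }0\le s'-s\le T .
\end{equation}
Summing \eqref{cons} over $j$ gives
\begin{equation}\label{total}
A+X=A_0+M+o(1).
\end{equation}
In particular, $\sup|X_j|$ is tight. By \eqref{chi}, $\chi_\vartheta\le(1+C_\vartheta\e^{\delta\ell}/\theta)\,\vartheta\e^{\lambda x}\zeta$. Therefore
\begin{equation}\label{chiX}
\la v_j,\chi_\vartheta\ra\le\vartheta X_j+o(1).
\end{equation}

\medskip
{\bf Step 3.} We choose a grid of times at which little mass is in transit. We have
\[
\hat X_j(s')=\int_0^{s'}\!\!\int\Psi(y,s'-s)\e^{\lambda y}W_j(\d s,\d y),\qquad\Psi(y,s)=\la k_s(y,\cdot),\zeta\ra .
\]
Since $\zeta\le1\wedge\e^{\delta x/2}$,
\begin{equation}\label{Psi}
\Psi(y,s)\le1\wedge\e^{\delta y/2-\delta^2s/4},\qquad\int_0^\infty\Psi(y,s)^2\d s\le C(1+y^+).
\end{equation}
Also $1+y^+\le C(1+\xi(y)^{2\beta-2})\log N$. Hence $\E\int_0^\tau X_j^2\d s\le C\log N$.

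Let $\upsilon$ be uniform on $(0,T)$ and independent of everything else, and include it in $\cF_0$. Let $0=s_0<s_1<\dots$ list the points of $\{0,t_N\}\cup((\upsilon+T\mathbb Z)\cap[0,t_N])$. We call $[s_k,s_{k+1}]$ the $k$th block, and write $\Delta_k$ for increments over it. Averaging over $\upsilon$ and using \eqref{intG}, together with Lemma \ref{L:fixed} for the last point, we get
\begin{equation}\label{grid}
\sum_{k:\,s_k\le\tau}\Big(G(s_k)+\sum_jX_j(s_k)^2\Big)=o(1).
\end{equation}

\medskip
{\bf Step 4.} We remove the stopping time. In this step $C_0$ denotes constants that do not depend on $K$ or $K'$.

By \eqref{mono} and \eqref{total}, the continuous martingale $A_0+M$ is at least $A-o(1)$. Optional stopping gives $\limsup_N\P(b(\tau)=K)\le\e^{-\lambda K}$.

For the other direction consider
\[
S=\sum_\vartheta\exp\big(-\vartheta(A_0+M)+\la u,\chi_\vartheta\ra\big),
\]
where $\vartheta$ runs over the powers of $2$ in $[1,\e^{\lambda K}]$. By \eqref{total} and \eqref{chiX}, with probability tending to one each term is at most $2\e^{-\vartheta A}$ throughout $[0,\tau]$. Apply Lemma \ref{L:exp} to $u$, regarded as a single label, and use \eqref{u2}. On the same event, the drift of $S$ is at most
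\[
\frac{C_0}\theta\sum_\vartheta(\vartheta A)^\alpha\e^{-\vartheta A}+\frac{C(n+n^2)}\theta\le\frac{C_0+C(n+n^2)}\theta .
\]
As $S\ge0$ and $S(0)\le C_0$, it follows that $\limsup_N\P(\sup S\ge x)\le C_0/x$.

Suppose that $b(\tau)=-K$, and let $s_k$ be the last grid point in $[0,\tau]$. By \eqref{mono}, \eqref{total} and \eqref{grid}, we have $A_0+M(s_k)\le A_0\e^{-\lambda K}+o(1)$. Hence $S(s_k)\ge K/C_0-o(1)$, and $\limsup_N\P(b(\tau)=-K)\le C_0/K$.

Together with Lemmas \ref{L:stab} and \ref{L:drift}, this proves
\begin{equation}\label{nostop}
\lim_{K\to\infty}\limsup_{K'\to\infty}\limsup_{N\to\infty}\P(\tau<t_N)=0 .
\end{equation}
Thus $\sup_{[0,t_N]}|b|$ is tight, and every convergence in probability proved on $[0,\tau]$ holds on $[0,t_N]$. The assertion that the final states are prepared now follows from Lemma \ref{L:fixed}.

\medskip
{\bf Step 5.} We show that only one label matters in each block. Put $\eta=\theta^{-1/3}$. Say that $j$ is \emph{quiet} in block $k$ if $G_j\le\eta$ on $[s_k-T,s_{k+1}]\cap[0,\tau]$, and \emph{active} otherwise.

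By \eqref{Gdom}, on this interval $G_j$ is dominated by a non-negative continuous local martingale that starts from $CT/\theta$ at time zero. The martingales for two different labels have non-increasing covariation. If each is stopped on reaching $\eta$, their product is therefore a supermartingale. So both labels are active with probability at most $(CT/(\theta\eta))^2$. There are $O(\theta/T)$ blocks. Hence, with probability tending to one, no block has two active labels.

Next we show that quiet labels produce little noise. Apply It\^o's formula and \eqref{dG} to the function that vanishes at $0$ and has derivative $(\eta-x)^+$. This gives $\E\int\ind_{G_j\le\eta}\,\d[H_j]\le C\eta$. Combining it with \eqref{intG} and
\[
\xi^2\le\eta^{1-\beta/2}\xi^\beta+\eta^{1-\beta}\xi^{2\beta},
\]
we obtain, for some $\iota>0$,
\begin{equation}\label{quiet}
\E\int\ind_{G_j\le\eta}\,\d Q_j=O(N^{-\iota}).
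\end{equation}
Thus $M_j^{\rm q}=\int\ind_{G_j\le\eta}\,\d M_j$ is negligible. It has the same increments as $M_j$ in blocks where $j$ is quiet.

For $s'$ in such a block, the integral for $\hat X_j(s')$ in Step 3 is unchanged if we insert the indicator of $\{G_j(s)\le\eta\text{ or }s'-s>T\}$. Hence
\begin{multline*}
\E\sum_{k:\,j\text{ quiet}}\int_{s_k}^{s_{k+1}}\hat X_j^2\,\d s\\
\le\E\int\Big(C(1+y^+)\ind_{G_j\le\eta}+\int_T^\infty\Psi(y,s)^2\d s\Big)\d Q_j\to0 .
\end{multline*}
For $y\le(\log N)^2$ the convergence follows from \eqref{Psi} and \eqref{quiet}. For larger $y$ it follows from $\int\xi^{2\beta-2}\d Q_j\le K'$. Since $X_j-\hat X_j=O(n)$, we deduce that
\begin{equation}\label{Xquiet}
\sum_{k:\,j\text{ quiet}}\int_{s_k}^{s_{k+1}}X_j^2\,\d s=o(1).
\end{equation}

\medskip
{\bf Step 6.} We compute the change over each block. The sum $\sum_k|\Delta_kM_j|^2$ has expectation at most $K'$. By \eqref{cons}, \eqref{grid} and \eqref{quiet},
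\begin{equation}\label{squares}
\sum_k|\Delta_kY_j-\Delta_kM_j|^2=o(1),\qquad\sum_{k:\,j\text{ quiet}}|\Delta_kY_j|^2=o(1).
\end{equation}
In particular, $\sum_k|\Delta_kY_j|^2$ and $\sum_k|\Delta_kA|^2$ are tight.

Put $a=\kappa A^{\kappa-1}$ and
\[
R_{k,j}=\Delta_kZ_j-a(s_k)\Delta_kY_j=\int_{s_k}^{s_{k+1}}(a-a(s_k))\,\d Y_j .
\]
Suppose that $j$ is quiet. Substitute \eqref{cons}, and integrate by parts in all terms except $E_j$. As $|\dot a|\le Cn$, we obtain
\begin{multline*}
|R_{k,j}|\le C\Big({\rm osc}_k(M_j^{\rm q}+L_j)\int_{s_k}^{s_{k+1}}n\,\d s\\
+|\Delta_kA|\,|X_j(s_{k+1})|+\int_{s_k}^{s_{k+1}}(n^2+n|X_j|)\,\d s\Big),
\end{multline*}
where ${\rm osc}_k$ is the oscillation over the block. By Doob's inequality, $T\,\E\sum_k{\rm osc}_k(M_j^{\rm q}+L_j)^2\to0$. The Cauchy--Schwarz inequality, \eqref{grid} and \eqref{Xquiet} then give
\begin{equation}\label{Rsum}
\sum_{k:\,j\text{ quiet}}|R_{k,j}|=o(1).
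\end{equation}

We now use $Z=(Z_1,\dots,Z_d)$ as coordinates for $(b,p)$, noting that $\sum_jZ_j=A^\kappa$. Let $\varphi$ be smooth with compact support in $\{\sum_jZ_j>0\}$, and define
\[
F_j(Z,y)=\varphi\big(Z+((A+y)^\kappa-A^\kappa)\mathbf e_j\big)-\varphi(Z),
\]
where the first term is taken to be zero for $y\le-A$. This function is smooth, and is constant in $y$ for large $|y|$. Its derivative at $y=0$ is $a\,\partial_j\varphi(Z)$. The substitution $y\mapsto Ay$ shows that $\cG\varphi=\sum_j\mathcal I_jF_j$, where
\[
\mathcal I_jF(Z)=\fa p_jA^\alpha\int_0^\infty\big(F(Z,y)-y\,\partial_yF(Z,0)\big)\frac{\d y}{y^{1+\alpha}} .
\]

Given a block, choose $j$ such that every $i\neq j$ is quiet. Then
\[
\Delta_kZ=\Delta_k(A^\kappa)\,\mathbf e_j+\sum_{i\ne j}\Delta_kZ_i\,(\mathbf e_i-\mathbf e_j).
\]
The first displacement changes $\varphi$ by exactly $F_j(Z(s_k),\Delta_kA)$, and $\Delta_kA=\sum_i\Delta_kY_i$. Expand to first order in the quiet increments. The terms containing $\partial_j\varphi$ cancel, and we are left with
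\begin{multline*}
\Big|\Delta_k\varphi(Z)-\sum_iF_i(Z(s_k),\Delta_kY_i)\Big|\\
\le C\sum_{i\ne j}\Big(|R_{k,i}|+|\Delta_kY_i|\sum_{i'}|\Delta_kY_{i'}|\Big).
\end{multline*}
By \eqref{squares} and \eqref{Rsum}, the sum of these errors is $o(1)$. The same decomposition of $\Delta_kZ$ shows that $\sum_k|\Delta_kZ|^2$ is tight.

We next replace $\Delta_kY_i$ by $\Delta_kM_i$. The nonlinear part of $F_i$ has $y$-derivative $O(|y|)$, so for this part \eqref{squares} suffices. For the linear part, the error is a partial sum of
\[
(a\,\partial_i\varphi(Z))(s_k)\,(\Delta_kL_i+\Delta_kE_i-\Delta_kX_i).
\]
The first term gives a transform of a negligible martingale, and the second has total variation $o(1)$. The third is $o(1)$ by summation by parts, \eqref{grid} and the tightness of $\sum_k|\Delta_kZ|^2$. Thus, uniformly in $l$,
\begin{equation}\label{discrete}
\varphi(Z(s_l))-\varphi(Z(0))=\sum_{k<l}\sum_jF_j(Z(s_k),\Delta_kM_j)+o(1).
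\end{equation}

\medskip
{\bf Step 7.} We identify the compensator of the sum in \eqref{discrete}. Fix $j$ and $\vartheta$. Let $\cE_k(s)$ be the local martingale of Lemma \ref{L:exp}, divided by its value at $s_k$. By \eqref{Ddot}, $D^\vartheta_j$ varies by at most $CT/\theta$ over a block. So, by \eqref{cons}, \eqref{mono}, \eqref{chiX} and \eqref{grid},
\[
\log\cE_k(s)\le-\vartheta(Y_j(s)-Y_j(s_k))+o(1)\le o(1),\qquad s\in[s_k,s_{k+1}].
\]
Let $\cE_k$ be the value at $s_{k+1}$ of this local martingale when it is stopped on reaching $2$, and not at $\tau$. Then $0\le\cE_k\le2$ and $\E[\cE_k|\cF_{s_k}]=1$. By \eqref{nostop}, with probability tending to one the level $2$ is never reached. In that case
\begin{equation}\label{expid}
\e^{-\vartheta\Delta_kM_j}=\cE_k\exp\big(\Delta_kD_j^\vartheta-\Delta_k\la v_j,\chi_\vartheta\ra\big)\quad\text{for all }k.
\end{equation}
By \eqref{grid}, $\sum_k|\Delta_k\la v_j,\chi_\vartheta\ra|=o(1)$. It follows that $\min_k\Delta_kM_j\ge-o(1)$, that $\sum_k(\cE_k-1)^2$ is tight, and that
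\[
\sum_k\big|\e^{-\vartheta\Delta_kM_j}-\cE_k-\Delta_kD_j^\vartheta\big|=o(1).
\]
Since $|\dot Z|\le Cn$, we also have $\sum_k\int_{s_k}^{s_{k+1}}|Z-Z(s_k)|^2\d s\le CT^2=o(\theta)$ on $\{\tau=t_N\}$.

Let $F(Z,y)=h(Z)(\e^{-\vartheta y}-1)$, with $h$ continuous. Then $\mathcal I_jF=\fa\Gamma(-\alpha)\vartheta^\alpha p_jA^\alpha h$. The preceding estimates and \eqref{Ddot} give
\begin{multline}\label{expcase}
\sum_{k<l}F(Z(s_k),\Delta_kM_j)\\
=\sum_{k<l}h(Z(s_k))(\cE_k-1)+\frac1\theta\int_0^{s_l}\mathcal I_jF(Z)\,\d s+o(1).
\end{multline}

Now set
\[
\Phi_l=\varphi(Z(s_l))-\varphi(Z(0))-\frac1\theta\int_0^{s_l}\cG\varphi(Z)\,\d s ,
\]
which is bounded by a constant $C_\varphi$. Fix $\varepsilon\in(0,1)$. Choose $K_1$ such that, for large $N$, with probability at least $1-\varepsilon$ we have $\sup|b|\le K_1$ and $\sum_{k,j}|\Delta_kM_j|^2\le K_1$.

In the variable $x=1-\e^{-y}$, the function $F_j$ is smooth on $\{|b|\le K_1\}\times[-1,1]$ and vanishes at $x=0$. Let $\varepsilon'>0$. By the Weierstrass theorem there is a polynomial $\tilde F_j$ in $x$, with coefficients continuous in $Z$ and no constant term, such that $|F_j-\tilde F_j|\le\varepsilon'x^2$ on this set. It is a finite sum of functions to which \eqref{expcase} applies.

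Let $\mathcal M_l$ be the sum of the corresponding martingales in \eqref{expcase}, omitting the increments for which $|b(s_k)|>K_1$. If $\varepsilon'$ is small enough, then:
\begin{itemize}
\item by \eqref{discrete} and \eqref{expcase}, $\max_l|\Phi_l-\mathcal M_l|\le\varepsilon$ with probability at least $1-2\varepsilon$, for large $N$;
\item the increments of $\mathcal M$ are bounded by a constant that does not depend on $N$;
\item by \eqref{expid}, with probability tending to one they are all bounded by $1+\sum_j\sup|F_j|$, which does not depend on $\varepsilon$.
\end{itemize}
Stop $\mathcal M$ when its modulus first exceeds $C_\varphi+1$. The final value of the stopped martingale has conditional mean zero given $\cF_0$. By the three properties, its $L^1$ distance from the final value of $\Phi$ is $O(\varepsilon)$ for large $N$. Letting $\varepsilon\to0$, we conclude that
\begin{equation}\label{mp}
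\E\Big[\varphi(Z(t_N))-\varphi(Z(0))-\frac1\theta\int_0^{t_N}\cG\varphi(Z)\,\d s\,\Big|\,\cF_0\Big]\to0\quad\text{in }L^1 .
\end{equation}

\medskip
{\bf Step 8.} Multiply $\e^{{\rm i}\nu b}q(p)$ by smooth cut-offs in $b$ that increase to $1$ and have uniformly bounded derivatives. Their images under $\cG$ are uniformly bounded and converge locally uniformly. As $\sup|b|$ is tight, \eqref{mp} extends to $\varphi=\e^{{\rm i}\nu b}q(p)$.

It also holds with $st_N$ in place of $t_N$, for every $s\in(0,1]$. Let $q$ range over a basis of the polynomials up to a given degree. The conditional expectations of $\e^{{\rm i}\nu b}q(p)$ then solve the linear integral equation associated with $\cG_\nu$, up to bounded errors that tend to zero in $L^1$ at each time. Gr\"onwall's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We first check that $\bar u(s)\to U_{b_0}$ in $\cH$, in the moving frame. Fix $k\in(c/2,\mu)$, so that $ck-k^2>r_0$. By Rothe's theorem, $r(\bar u(s,x))\le ck-k^2$ for all large $s$ and $x$. At any fixed time $\bar u$ has a Gaussian right tail. The comparison principle therefore gives $\bar u(s,x)\le C\e^{-kx}$, uniformly in large $s$, and dominated convergence applies.

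For fixed $s$ we have $\|v_j(s)-p_j^0\bar u(s)\|\to0$ in probability. Indeed, the nonlinearity is Lipschitz and the stochastic convolution has mean square $O(1/N)$ in $\cH$, so Gr\"onwall's lemma applies. Moreover, $\E\la u(s),\e^{\beta\lambda x}\ra\le C\e^{Cs}$. Hence, if $s_N\to\infty$ slowly enough, the states $v_j(s_N,\cdot+b_0)$ are prepared, with weights $p^0$.

Given $0<t^1<\dots<t^l$, apply Proposition \ref{P:step} on each interval between consecutive times in $s_N,\theta t^1,\dots,\theta t^l$, recentring the front each time. Comparison with \eqref{semigroup} shows that the positions and weights converge jointly in law to $(B_{t^i},P_{t^i})_{i\le l}$. The states at these times are prepared, so the profiles converge in $\cH$.

Finally, the drift and the noise coefficients in \eqref{labels} are bounded. The mild formulation over the last unit of time and Kolmogorov's criterion show that the profiles are tight in $C(\R)$. This gives locally uniform convergence.
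\end{proof}

\section{Application to genealogies}\label{S:gen}

Let $\Lambda(\d x)=x^2\mathsf n(\d x)$, where $\mathsf n$ is the image of $\fa y^{-1-\alpha}\d y$ under $y\mapsto1-(1+y)^{-\kappa}$. Explicitly,
\begin{equation}\label{Lambda}
\mathsf n((x,1))=\frac{\fa}{\alpha}\big((1-x)^{-1/\kappa}-1\big)^{-\alpha},\qquad0<x<1 .
\end{equation}
Let $\Pi$ be the $\Lambda$-coalescent \cite{Pit,Sag} on $\{1,\dots,k\}$. At rate $\mathsf n(\d x)$, each block is chosen independently with probability $x$, and the chosen blocks merge.

To observe the ancestry of a sample at several times, fix $0<s_1<\dots<s_l\le t$ and an integer $J$. Start with a single label. At each time $\theta(t-s_i)$, split every label into $J$ sub-labels of equal density, and let the enlarged system evolve by \eqref{labels}. This amounts to giving each individual then alive an independent uniform mark in $\{1,\dots,J\}$, which its descendants inherit.

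At time $\theta t$, sample $k$ individuals at the positions $c\theta t+x_1,\dots,c\theta t+x_k$, where $x_1,\dots,x_k\in\R$ are fixed. Given the densities, their labels are independent, with probabilities $v_j/u$ at the respective positions. (They are chosen arbitrarily if $u=0$ there.) Each sampled individual then carries $l$ marks.

\begin{prop}\label{P:gen}
Under Assumptions \ref{A1} and \ref{A2}, the marks of the sample converge in law as $N\to\infty$. The limit is obtained by giving independent uniform marks to the blocks of each of $\Pi(s_1),\dots,\Pi(s_l)$.
\end{prop}

Two distinct blocks receive the same mark with probability $1/J$, and $J$ is arbitrary. So the proposition identifies all finite-dimensional distributions of the limiting ancestral partition.

\begin{proof}
Splitting the labels of a prepared state gives a prepared state, whose weights are the product of the old weights and the uniform law. We may therefore iterate Proposition \ref{P:step} as in the proof of Theorem \ref{T:main}. Since $U>0$, the vectors $(v_j/u)_j$ at the $k$ sampling positions converge jointly in law to the same random vector. This vector is obtained by running $P$ over the successive time intervals, and splitting it uniformly at the start of each.

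We use the duality between $P$ and $\Pi$, see \cite{DK,BLG}. It states that $k$ independent draws from $P_s$, with $P_0=p$, have the same law as the labels obtained by giving the blocks of $\Pi(s)$ independent labels with law $p$. Apply this to each interval in turn, starting with the most recent, and use the Markov property of $\Pi$.
\end{proof}

\begin{rem}\rm
For $k=2$ we obtain the counterpart for fronts of the split time studied in \cite{HHKP}. In units of $N^{\alpha-1}$, the time back to the most recent common ancestor is exponential in the limit. By \eqref{gammaint}, its rate is
\[
\Lambda((0,1))=\fa\,\Gamma(-\alpha)\Big(\frac{\Gamma(2\kappa+\alpha)}{\Gamma(2\kappa)}-\frac{2\Gamma(\kappa+\alpha)}{\Gamma(\kappa)}\Big).
\]
\end{rem}

\begin{prop}\label{P:notbeta}
For every $f$ satisfying Assumption \ref{A1},
\[
\kappa>\frac{(1+\alpha)^2}{4\alpha}>1 .
\]
Consequently $\Pi$ is not a linear time change of a {\rm Beta}$(2-\alpha',\alpha')$-coalescent for any $\alpha'\in(0,2)$.
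\end{prop}

\begin{proof}
Identity \eqref{hardy} with $h=U$ gives $\|U'\|^2>\frac{c^2}4\|U\|^2$, and $c^2/r_0=(1+\alpha)^2/\alpha$. This proves the inequality.

For the Beta$(2-\alpha',\alpha')$-coalescent, the tail corresponding to \eqref{Lambda} is a multiple of $((1-x)/x)^{\alpha'}$. Comparing the two as $x\to0$ forces $\alpha'=\alpha$. Comparing them as $x\to1$ forces $\alpha'=\alpha/\kappa$. These conditions are incompatible.
\end{proof}

\begin{rem}\rm
For $f(u)=u(1-u)(1+2\alpha u)$ one has $\mu=\sqrt\alpha$ and $U(x)=(1+\e^{\mu x})^{-1}$. Under the probability measure proportional to $U^2\e^{cx}\d x$, the variable $1-U$ has the Beta$(1+1/\alpha,1-1/\alpha)$ law. Since $U'=-\mu U(1-U)$, this gives
\[
\kappa=\frac{(\alpha+1)(2\alpha+1)}{6\alpha}.
\]
In this example $\kappa$ increases from $1$ to $5/4$ across the semi-pushed regime. Up to a time change, the coalescent tends to the Bolthausen--Sznitman coalescent as $\alpha\downarrow1$, and to Kingman's coalescent as $\alpha\uparrow2$.
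\end{rem}

\end{document}
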